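\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dist}{\mathtt{dist}}
\newcommand{\cells}{\mathtt{cells}}
\newcommand{\cost}{\mathtt{cost}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LS}{\mathcal{S}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{property}{Property}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Composite text indexes of attractor size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The size $\gamma$ of a smallest string attractor is an asymptotic lower bound
on the number of LZ77 factors, on the number of BWT runs and on the size of
every grammar, but the published indexes based on attractors take a logarithmic
factor more than $\gamma$ words. We describe a data structure that takes
$O(\gamma)$ words for every string of length $n$. Given a pattern of length
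$m$, it decides whether the pattern occurs, returns one occurrence if it does,
and computes the matching statistics and the maximal exact matches of the
pattern, all in $O(m\log^6 n)$ worst-case time. The structure combines backward
search with two-dimensional grids at every scale of length: backward search
provides the coordinates of a grid query, and grid queries implement backward
search at the next scale, so the text is never extracted. The space bound
follows from a new property of attractors: the $O(\gamma\log n)$ points of all
the grids are so clustered that they can be stored in a constant number of bits
each, on average, while supporting range counting.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Most of the ways to compress a highly repetitive string of length $n$ are
limited by a single quantity, the size $\gamma$ of its smallest \emph{string
attractor} \cite{KP18}. The number $z$ of LZ77 factors, the number $r$ of runs
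in the Burrows-Wheeler transform (BWT), the size $g_{rl}$ of a run-length
grammar and the size $b$ of a bidirectional macro scheme are all
$\Omega(\gamma)$. How far down this hierarchy a string can still be
\emph{searched} efficiently is a basic open problem of compressed indexing
\cite{Nav21}. In this paper we show that one can go all the way down to
$\gamma$. Specifically, we describe an index of $O(\gamma)$ words that finds an
occurrence of a pattern of length $m$, or establishes that there is none, in
$O(m\log^6 n)$ time. Earlier indexes based on attractors take
$O(\gamma\log(n/\gamma))$ words \cite{NP19,CEKNP21}. This has been lowered to
$O(\delta\log\frac{n\log\sigma}{\delta\log n})$ words \cite{KNO24}, where
$\sigma$ is the alphabet size and $\delta\leq\gamma$ is the substring
complexity, and fast searches are also known in $O(g_{rl})$ words
\cite{CEKNP21} and in $O(r)$ words \cite{GNP20}. Our space bound is never
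asymptotically larger than any of these, and it is smaller than all of them by
a factor $\Omega(\log n)$ on Thue-Morse strings, in which $\gamma$ is constant
and $b=\Theta(\log n)$ \cite{BFIKMN21}. Even the existence of an encoding of
$O(\gamma)$ words is listed as open in \cite{SB26}. Any index is such an
encoding, but our subject is the time to query it.

The same index computes the matching statistics of the pattern, and hence its
maximal exact matches, within the same time. Near-linear time was known for
this task in $O(\delta\log(n/\delta))$ words, whereas the bound in $O(g_{rl})$
words was $O(m^2\log^{\epsilon}n)$ \cite{Nav23}; see also \cite{Gao22}. Other
fast solutions add $O(r)$ words \cite{BGI20} or a suffixient set
\cite{CDGKMOP24} to a representation of the text that supports random access,
and no such representation with polylogarithmic access time is known in $O(z)$
or $O(r)$ words \cite{DK26}. We do not use random access.

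We start from an idea of Belazzougui, Cunial, Gagie, Prezza and Raffinot
\cite{BCGPR15}. They combine the grid of an LZ77 index \cite{KU96} with the
run-length BWTs of the text and of its reverse, so that backward search
\cite{FM05}, rather than extraction of the text, gives the exact sides of every
query rectangle. We apply this combination at $O(\log n)$ scales, and we also
use it in the opposite direction: the grids of one scale take the place of the
two BWTs of the next. The points of our grids are a variant of the
synchronizing positions of Kempa and Kociumaka \cite{KK19}, from whom we also
take the treatment of periodic substrings by roots and exponents. Range
counting on synchronizing positions at all scales appears in their compressed
suffix array \cite{KK23}, which spends a constant number of words per point.
Our main technical result is that a constant number of \emph{bits} per point
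suffices. To obtain a position in the text we use a second idea of
\cite{BCGPR15}: a structure that stores no text can be searched blindly, once
another structure has certified that the search will succeed.

The larger indexes mentioned above are faster than ours, and they report all
the occurrences of a pattern. Ours returns one occurrence and does not count
the others. We have not tried to optimize the exponent of the logarithm.

\section{Preliminaries}\label{sec:preliminaries}

Let $T$ be a string of length $n$ that consists of $n-1$ characters from
$\Sigma=[1..\sigma]$, with $\sigma\leq n^{O(1)}$, followed by $\#=0$. Patterns
are strings on $\Sigma$ of length at most $n^{O(1)}$. We work in the RAM model
with words of $\Theta(\log n)$ bits, logarithms are binary, and we assume
$n>72$. We extend $T$ to all integer positions with period $n$, which does not
change the set of its substrings without $\#$. Unless stated otherwise,
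positions are counted modulo $n$. We write $T[a..b)$ for $T[a..b-1]$,
$\varepsilon$ for the empty string, and $R^\infty$ for $RRR\cdots$. A substring
of $W$ that starts at $W[o+1]$ is said to be at \emph{offset} $o$.

A set $\Gamma\subseteq[1..n]$ is an \emph{attractor} if every nonempty
substring of $T[1..n]$ has an occurrence that contains a position of $\Gamma$.
We fix any attractor and we set $\gamma=|\Gamma|$. Note that $n\in\Gamma$. A
\emph{boundary} is a position $g$ such that $g$ or $g-1$ is in $\Gamma$ modulo
$n$, and $\dist(v)$ is the distance from position $v$ to the closest boundary.
An occurrence $T[a..b)$ \emph{crosses} $g$ if $a<g<b$. There are at most
$2\gamma$ boundaries, and \emph{every substring of length at least two has an
occurrence that crosses a boundary}.

We use Karp-Rabin fingerprints \cite{KR87} in a prime field of size $n^{O(1)}$,
larger than $\sigma$ and than $2n^4$. We fix a base for which distinct
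substrings of $T$ of the same length, at most $n$, have distinct fingerprints:
by a union bound, at least half of all bases qualify. Then we draw two
independent random polynomials $h_0$ and $h_1$ of degree at most four on the
same field. All expectations refer to this choice, which is made at
construction time.

The index is organized in $O(\log n)$ \emph{levels}. Level $k$ has a parameter
$t_k$, where $t_0=2$ and $t_{k+1}=\lceil 3t_k/2\rceil\leq 5t_k/3$, and the last
level is the first with $36t_k\geq n$. The following notions are relative to a
level $k$, and we write $t=t_k$ and $\Lambda=64t$. A string is \emph{periodic}
if its smallest period $p$ is at most $t$, and its \emph{root} is the
lexicographically smallest rotation of its first $p$ characters. A root $R$ is
primitive, so it occurs in $R^\infty$ only at offsets that are multiples of
$p$. By the theorem of Fine and Wilf \cite{FW65}, every substring of length at
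least $2p$ of such a string has the same smallest period and the same root.
Thus, two periodic substrings that overlap by at least $2t$ characters have the
same root, and their union is periodic. A \emph{stretch} of a string is an
occurrence of a periodic substring of length at least $8t$ that cannot be
extended without breaking its period. A \emph{window} is a string of length
$10t$, and its \emph{hash} is the value of $h_{k\bmod 2}$ on its fingerprint.

\begin{definition}
A \emph{periodic core} is a string $R^{\lceil 8t/p\rceil}$, where $R$ is a root
of length $p\leq t$. An \emph{aperiodic core} is a string of length $11t$ in
which none of the $t+1$ windows is periodic, and in which the first or the last
window has minimum hash.
\end{definition}

An occurrence of a periodic core $C$ at position $c$ of $T$ is \emph{first} if
$C$ does not occur at $c-p$, and it is \emph{last} if $C$ does not occur at
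$c+p$. Every occurrence of an aperiodic core is both first and last. An
\emph{anchor} is an occurrence of a core that is first or last. The proof of
the following lemma is in the appendix.

\begin{lemma}\label{lemma:cores}
Every string of length $12t$ contains a core. An aperiodic core starts at a
given position of $T$ with probability $O(1/t)$. In any $t$ consecutive
positions of $T$, only $O(1)$ distinct periodic cores, and only $O(1)$ anchors
of periodic cores, can start.
\end{lemma}

A \emph{point} is an anchor whose starting position $c$ satisfies
$\dist(c)\leq\Lambda$. By Lemma \ref{lemma:cores}, a level has $O(\gamma)$
points in expectation. We say that a string $W$ \emph{certifies} an occurrence
of a core inside $W$ if this is an anchor in every occurrence of $W$ in $T$.
Aperiodic cores are always certified. If a stretch of $W$ does not reach the
left end of $W$, then $W$ certifies that the leftmost occurrence of the
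periodic core of the stretch is first, and symmetrically on the right. Choosing
an occurrence of $W$ that crosses a boundary, we get:

\begin{property}\label{obs:complete}
If a substring $W$ of $T$ with $|W|\leq\Lambda$ certifies an occurrence of a
core, then that occurrence is a point in some occurrence of $W$.
\end{property}

In particular, the number $N_C$ of points of a core $C$ is positive whenever
$C$ occurs in $T$. Given $C$ and a position $c$, let $U(c)=T[c-\Lambda..c)$ and
$V(c)=T[c+|C|..c+|C|+\Lambda)$. The \emph{left key} of a point $c$ is $U(c)C$,
and its \emph{right key} is $CV(c)$. Right keys are compared lexicographically,
and left keys are compared lexicographically after reversal. We assign to every
point of $C$ two coordinates in $[0..N_C)$. Its $x$ coordinate is its rank by
left key, with ties broken by right key and then by position. Its $y$
coordinate is its rank by right key, with ties broken by left key and then by
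position. We call the result the \emph{grid} of $C$. We denote by $\X_C$ and
$\Y_C$ the sorted lists of left and right keys, by $\Y^\circ_C$ the sublist of
$\Y_C$ that comes from last points, and by $\X^\circ_C$ the sublist of $\X_C$
that comes from first points.

\subsection{Relationships among attractors, stretches, and grid cells}

Let $\cells_C(K)$ be the number of distinct pairs
$(\lfloor x/K\rfloor,\lfloor y/K\rfloor)$ over all points $(x,y)$ in the grid
of $C$, and let
\[
\cost(C)=N_C+\sum_{K}\cells_C(K)\log K,
\]
where $K$ ranges over the numbers $2^{2^j}\leq N_C$ with $j\geq0$. We will
store the grid in $O(\cost(C))$ bits. An arbitrary permutation can have cost
$\Theta(N_C\log N_C)$: the purpose of this section is to show that the grids of
a string cost much less. We begin with a bound on stretches. We say that a
boundary $g\in[1..n]$ \emph{marks} a stretch $T[a..b)$ if $a\leq g\leq b$ and
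$b-a\leq3\Lambda$.

\begin{lemma}\label{lemma:marks}
The sum of $\log(t/p)$, over all levels and over all pairs of a boundary and of
a stretch that it marks, is $O(\gamma\log n)$, where $p$ is the smallest period
of the stretch.
\end{lemma}
\begin{proof}
Fix $g$. A marked stretch extends for at least $4t$ characters on one side of
$g$, say on the right. There are at least $\log(t/p)$ powers of two
$s\in[2p..4t]$. For each of them $T[g..g+s)$ has smallest period $p$, so $g$
and $s$ determine the stretch. A stretch is marked in $O(1)$ levels, since its
length must lie between $8t$ and $3\Lambda$. Thus each of the $O(\log n)$
values of $s$ is counted $O(1)$ times.
\end{proof}

Next, we weight the positions of $T$ by their distance from the attractor. Let
\[
w(v)=\frac{t^2}{(t+\dist(v))^2}.
\]
The sum of all weights is $O(\gamma t)$, and positions at distance $O(t)$ from
each other have the same weight up to a constant factor. We associate with
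every core $C$ a set of weighted positions, called \emph{atoms}. If $C$ is
aperiodic, its atoms are its occurrences $c$, with weight $w(c)$. If $C$ is
periodic with root length $p$, we call $c$ \emph{left-good} if
$T[c..c+|C|)$ agrees with $C$ on the first $4t$ characters, and
\emph{right-good} if it agrees with $C$ on the last $4t$ characters. The atoms
are the positions that are left-good or right-good. An atom has weight $w(c)$
if it is an anchor of $C$, and weight $w(c)p/t$ otherwise. If it is not
left-good (respectively, not right-good), we replace $U(c)$ (respectively,
$V(c)$) by $\Lambda$ copies of a dummy character that does not occur in $T$.

We denote by $\nu(H,H')$ the total weight of the atoms $c$ such that $U(c)$
ends with $H$ and $V(c)$ starts with $H'$, and we set
$M_C=\nu(\varepsilon,\varepsilon)$. Every point is an atom of weight
$\Omega(1)$, thus $N_C=O(M_C)$.

Finally, we measure how fast the context of a boundary $g$ becomes rare. For
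$s\geq1$, let
\[
f^{\rightarrow}_g(s)=\sum_{v\,:\,T[v..v+s)=T[g..g+s)}\frac{1}{(s+\dist(v))^2}.
\]
We define $f^{\leftarrow}_g(s)$ and $f^{\leftrightarrow}_g(s)$ in the same way,
using conditions $T[v-s..v)=T[g-s..g)$ and $T[v-s..v+s)=T[g-s..g+s)$,
respectively. These functions do not depend on the level or on the hashes, they
are nonincreasing in $s$, and they lie between $1/s^2$ and $n$. To every pair
of a boundary $g\in[1..n]$ and of an anchor of a core $C$ at an integer
position $c$ with $|g-c|\leq2\Lambda$, we assign the \emph{charge}
\[
\kappa(g,c)=\alpha\cdot
\frac{f^{\rightarrow}_g(t)}{f^{\rightarrow}_g(3\Lambda)}\cdot
\frac{f^{\leftarrow}_g(t)}{f^{\leftarrow}_g(3\Lambda)}\cdot\xi .
\]
Here $\alpha\geq1$ is a sufficiently large constant, and $\xi\geq1$ is defined
as follows. If $C$ is aperiodic and $c<g<c+|C|$, then
$\xi=f^{\leftrightarrow}_g(u)/f^{\leftrightarrow}_g(3\Lambda)$, where
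$u=\min\{g-c,\,c+|C|-g,\,t\}$. If $C$ is periodic and $g$ marks the stretch
that contains the anchor, then $\xi=t/p$. In all other cases $\xi=1$.

\begin{lemma}\label{lemma:budget}
In every level, the expectation of $\sum_C M_C$ is $O(\gamma)$. The expected
sum of the logarithms of all charges, over all levels, is $O(\gamma\log n)$.
\end{lemma}
\begin{proof}
Any $t$ consecutive positions contain $O(1)$ anchors in expectation. A position
is left-good for at most one periodic core. If the root of this core has length
$p$, then none of the next $p-1$ positions is left-good for any core, since the
two periodic strings of length $4t$ would overlap enough to have the same root.
Thus the values $p/t$ of the left-good positions among $t$ consecutive ones add
up to at most two. The same holds for right-good positions, if we group them by
$c+|C|$. It follows that the expectation of $\sum_C M_C$ is
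$O(\sum_v w(v)/t)=O(\gamma)$.

For the second claim, fix $g$. In every level $g$ belongs to $O(1)$ pairs in
expectation, so $\alpha$ contributes $O(\log n)$. Every integer lies in $O(1)$
of the intervals $[t..3\Lambda]$, so the logarithms of the two fractions
telescope to $O(\log n)$. A stretch contains at most two anchors of its core,
so the factors $t/p$ are covered by Lemma \ref{lemma:marks}. For the remaining
values of $\xi$, let
$\eta_s=\log(f^{\leftrightarrow}_g(s)/f^{\leftrightarrow}_g(s+1))\geq0$. Every
$u<t$ arises from two positions $c$, value $u=t$ arises from $O(t)$ positions,
and an aperiodic core starts at each of them with probability $O(1/t)$. The
expected contribution of a level is therefore
\[
O\Big(\frac1t\sum_{u=1}^{t}\ \sum_{s=u}^{3\Lambda-1}\eta_s\Big)
=O\Big(\sum_{s<3\Lambda}\frac{s}{t}\,\eta_s\Big).
\]
For a fixed $s$, the values $s/t$ of the levels with $3\Lambda>s$ add up to
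$O(1)$. The claim follows, since the sum of $\eta_s$ over all $s=O(n)$ is
$O(\log n)$.
\end{proof}

The next lemma is where the attractor is used. Every nonempty cell yields a
substring of $T$, which must cross a boundary somewhere. Either the context of
that boundary becomes much rarer at this level, or the cell is a likely
continuation of the context, and there cannot be many likely continuations.

\begin{lemma}\label{lemma:cells}
Let $2\leq K\leq N_C$. Then $\cells_C(K)$ is at most $O(M_C\log K/\sqrt K)$
plus the number of pairs $(g,c)$ of core $C$ with $\kappa(g,c)>\sqrt K$.
\end{lemma}
\begin{proof}
We call \emph{left separators} the strings $U(c)$ of the points whose $x$
coordinate is a multiple of $K$. If $C$ is periodic with root $R$, we add the
string of length $\Lambda$ that is a suffix of a power of $R$, and we call it
the \emph{periodic separator}. Left separators partition all strings of length
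$\Lambda$, sorted by their reversals, into $O(N_C/K)$ \emph{left classes}:
every separator is a class, and so is every maximal interval without
separators. We define right separators and right classes symmetrically. A
\emph{box} is a pair of a left and of a right class that contains
$(U(c),V(c))$ for some point $c$.

The points in a left class that is not a separator have the same
$\lfloor x/K\rfloor$. If the left class of a box is a separator, the points of
the box have consecutive $x$ coordinates, by our rule for ties. The same holds
for $y$, and if both classes are separators the points of the box appear in the
same order on both axes. Thus every multiple of $K$, on each axis, adds at most
one cell to at most one box, and $\cells_C(K)$ exceeds the number of boxes by
$O(N_C/K)$ at most. Only $O(N_C/K)$ boxes have a periodic separator as one of
their classes, and we ignore them from now on.

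\emph{Assigning a pair to a box.} Take a point $c_0$ of the box. Let $U'$ be
the shortest suffix of $U(c_0)$ that is not a suffix of a left separator, or
$U(c_0)$ itself if this is a separator. Let $V'$ be the prefix of $V(c_0)$
defined symmetrically. Both are nonempty. All strings of length $\Lambda$ that
end with $U'$ belong to the left class of the box, and all those that start
with $V'$ belong to its right class. Choose an occurrence of $U'CV'$ that
crosses a boundary $g\in[1..n]$, and let $c$ be the position of $C$ in it. If
$C$ is periodic, then both $U'$ and $V'$ break its period, so $U'CV'$ contains
the whole stretch and the two characters that flank it. In all cases $c$ is
therefore an anchor, and $|g-c|\leq2\Lambda$. Distinct boxes receive distinct
pairs $(g,c)$, because $c$ determines the box. It remains to count the boxes
with $\kappa(g,c)\leq D$, where $D=\sqrt K$. By symmetry, we count just those
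with $g\leq c+|C|/2$.

Let $H=T[g..c)$ if $g<c$, and let $H=\varepsilon$ otherwise. Then $H$ is a
proper suffix of $U'$, and we claim that
\begin{equation}\label{eq:likely}
\nu(H,V')\geq\nu(H,\varepsilon)/D .
\end{equation}
Assume first that $C$ is aperiodic and $g>c$. Every occurrence of $C$ contains
$T[g-u..g+u)$ at a fixed offset, thus
$\nu(\varepsilon,\varepsilon)=O(t^2f^{\leftrightarrow}_g(u))$. Every occurrence
of $T[g-3\Lambda..g+3\Lambda)$ contains $CV'$ at a fixed offset, thus
$\nu(\varepsilon,V')=\Omega(t^2f^{\leftrightarrow}_g(3\Lambda))$. The ratio of
the two is at most $\kappa(g,c)$, which proves (\ref{eq:likely}).

In all other cases we have $\nu(H,\varepsilon)=O(t^2f^{\rightarrow}_g(t))$.
Indeed, if $C$ is aperiodic or $H\neq\varepsilon$, every atom $c'$ that is
counted has an occurrence of $H\cdot C[1..4t]$, and hence of $T[g..g+t)$, at
$c'-|H|$. If $C$ is periodic and $H=\varepsilon$, then $T[g..g+t)$ is a
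substring of $R^\infty$, so it occurs at a fixed offset in the first $4t$
characters of $C$, and at a fixed offset in the last $4t$. Conversely, let $v$
be an occurrence of $T[g..g+3\Lambda)$. Position $v+c-g$ is an occurrence of
$C$ if $g\leq c$, and it is right-good otherwise, so it is an atom counted by
$\nu(H,V')$. Its weight is $\Omega(w(v)/\xi)$. This is clear if $C$ is
aperiodic or if $g$ marks the stretch of $c$. Otherwise $g$ lies strictly to
the left of the stretch, so $HCV'$ contains the stretch and both its flanking
characters, and $v+c-g$ is an anchor. Thus
$\nu(H,V')=\Omega(t^2f^{\rightarrow}_g(3\Lambda)/\xi)$, and (\ref{eq:likely})
follows again.

\emph{Boxes with $\nu(H,\varepsilon)<K$.} Fix a left class. The strings that
end with $H$ form an interval that meets the class and contains a separator, so
$H$ is a suffix of one of at most two separators that coincide with the class
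or delimit it. Moreover $\nu(H,\varepsilon)\geq w(c)=\Omega(1)$. We divide the
boxes of the class into $O(\log K)$ groups, according to this separator and to
$\lfloor\log\nu(H,\varepsilon)\rfloor$. The shortest string $H_0$ of a group is
a suffix of all the others, so every box in the group satisfies
\[
\nu(H_0,V')\geq\nu(H,V')\geq\nu(H,\varepsilon)/D>\nu(H_0,\varepsilon)/(2D).
\]
These boxes have distinct right classes, so the left-hand sides count disjoint
sets of atoms, and the group has fewer than $2D$ boxes. The total over all left
classes is $O((N_C/K)D\log K)$.

\emph{Boxes with $\nu(H,\varepsilon)\geq K$.} Here we use the covering argument
of the Hardy-Littlewood maximal inequality. If $j$ left separators end with
$H$, then at least $(j-2)K$ points are counted by $\nu(H,\varepsilon)$. Thus
the strings that end with $H$ meet $O(\nu(H,\varepsilon)/K)$ left classes. Fix
a right class $J$, and let $M_J$ be the weight of the atoms $c'$ with
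$V(c')\in J$. Among the strings $H$ of the boxes of this kind in $J$, keep
those that do not have another one as a proper suffix. They select disjoint
sets of atoms, so by (\ref{eq:likely}) their values $\nu(H,\varepsilon)$ add up
to at most $DM_J$. The left class of each of these boxes contains a string that
ends with a kept $H$, so there are $O(DM_J/K)$ such boxes. The total over all
right classes is $O(DM_C/K)$. Since $N_C=O(M_C)$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:cost}
The expected sum of $\cost(C)$, over all levels and over all cores that occur
in $T$, is $O(\gamma\log n)$.
\end{theorem}
\begin{proof}
The sum of $\log^2K/\sqrt K$ over all $K=2^{2^j}$ converges, and the sum of
$\log K$ over all such $K$ with $\sqrt K<\kappa$ is at most $4\log\kappa$. By
Lemma \ref{lemma:cells}, $\cost(C)$ is $O(M_C)$ plus four times the sum of the
logarithms of the charges of $C$, at most. We conclude by Lemma
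\ref{lemma:budget}.
\end{proof}

\subsection{Compact data structures}\label{sec:tools}

We store a nondecreasing sequence $0=a_0\leq a_1\leq\dots\leq a_N\leq n^{O(1)}$
in $O(\sum_i\log(2+a_i-a_{i-1}))$ bits, by writing its gaps with Elias codes
\cite{Eli75}. After every $\lceil\log n\rceil$ bits of the encoding we sample
the index, value and address of the current element. This increases space by a
constant factor, and it lets us access an element, or count the elements below
a threshold, in $O(\log n)$ time. Short encodings have no samples, so there is
no additive term. We use such sequences for bitvectors with rank support, and
to address concatenated tables of variable length: a collection of tables
indexed by integers in $[0..N]$ takes $O(N)$ bits plus a constant times their
total length. We also use the fact that a minimal perfect hash function on $N$
keys of $O(\log n)$ bits takes $O(N+\log n)$ bits and can be evaluated in
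constant time \cite{HT01}. The following lemma is proved in the appendix.

\begin{lemma}\label{lemma:counting}
The grid of $C$ can be stored in $O(\cost(C))$ bits so that the number of
points in a rectangle can be computed in $O(\log^4n)$ time.
\end{lemma}

The \emph{interval} of a string $W$ in a sorted list of strings, all of length
at least $|W|$, is the pair $(a,b)$ such that $a$ strings have their prefix of
length $|W|$ smaller than $W$, and $b$ strings have it smaller than or equal to
$W$. Its \emph{size} is $b-a$. Note that the interval is defined even if $W$
does not occur in $T$. Intervals in lists of left keys are defined
symmetrically, using suffixes.

\begin{property}\label{obs:transfer}
Let $\LS$ and $\LS'$ be sorted lists of strings of length at least $\lambda$,
such that every string in $\LS'$ shares its first $\lambda$ characters with
some string in $\LS$. There is a table of $O(|\LS|+|\LS'|)$ bits that converts
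the interval in $\LS$ of any string of length at most $\lambda$ into its
interval in $\LS'$, in $O(\log n)$ time.
\end{property}
\begin{proof}
For every string in $\LS'$ we store the index, counted from one, of the first
string in $\LS$ with the same prefix of length $\lambda$. This sequence is
nondecreasing. To convert $(a,b)$, we count its elements that are at most $a$
and those that are at most $b$.
\end{proof}

\section{Combining backward search and grids}\label{sec:search}

In this section we describe how to decide whether a substring $W$ of the
pattern occurs in $T$. As in \cite{BCGPR15}, we split $W$ in two parts, we
compute the interval of the left part and the interval of the right part, and
we query a grid with the resulting rectangle. The two parts overlap in a core.
We cannot afford to store the keys, so the main task is to compute the
intervals. We describe this only for right keys: every table has a mirror image
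for left keys, in which first and last points exchange their roles.

Let $W$ be a string that starts with a core $C$. If $C$ is periodic with root
$R$, we write $W=R^eZ$, where $e$ is the largest integer such that $W$ starts
with $R^eC$. We call $e$ the \emph{exponent} and $Z$ the \emph{tail} of $W$,
and we say that $W$ is \emph{low} (respectively, \emph{high}) if it has a
mismatch with $R^\infty$, and its character at the first mismatch is smaller
(respectively, larger). The keys in $\Y^\circ_C$ are exactly the keys in $\Y_C$
with exponent zero. If $C$ is aperiodic, the tail of $W$ is $W$ itself, and
$\Y^\circ_C=\Y_C$. The following lemma shows that it suffices to handle tails.

\begin{lemma}\label{lemma:periodic}
Let $C$ be a periodic core that occurs in $T$, with root $R$ of length $p$, and
let $\mu_C$ be the number of pairs of a boundary and of a stretch with root $R$
that it marks, in the level of $C$. There are tables of
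$O(N_C+\mu_C\log(t/p))$ bits with the following property. Let $W$ start with
$C$, with $|W|\leq60t$. Given its length, its exponent, whether it is low, high
or neither, and the interval of its tail in $\Y^\circ_C$, we can compute the
interval of $W$ in $\Y_C$ in $O(\log^4n)$ time.
\end{lemma}
\begin{proof}
We first handle the prefixes of $R^\infty$ of length between $|C|$ and $61t$.
The \emph{exit} of a low or high key is the length of its longest common prefix
with $R^\infty$. List $\Y_C$ consists of the low keys by increasing exit,
followed by the prefixes of $R^\infty$, followed by the high keys by decreasing
exit. Thus we just need to count the low keys and the high keys whose exit is
smaller than $|W|$.

Let $N^\circ=|\Y^\circ_C|$, and for $\varphi\in[0..p)$ let $\rho(\varphi)$ be
the number of keys in $\Y^\circ_C$ with exit smaller than $|C|+\varphi$. We
encode a length $|C|+ep+\varphi$ by the integer $eN^\circ+\rho(\varphi)$. If
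this length is the exit of a key, then by Property \ref{obs:complete} some key
in $\Y^\circ_C$ has exit $|C|+\varphi$, so $\rho(\varphi)<N^\circ$, and
$\rho(\varphi)<\rho(\varphi')$ for all $\varphi'>\varphi$. It follows that an
exit is smaller than $|W|$ iff its code is smaller than the code of $|W|$. The
latter is known, since its term $\rho(\varphi)$ equals $N^\circ$ minus the size
of the interval of the tail. For $W=R^eC$ we do not even need this interval,
because $\rho(0)=0$.

We store the codes of the low keys and those of the high keys as two
nondecreasing sequences, with values in $O(N_Ct/p)$. Repeated values and values
smaller than $N^\circ$ take $O(N_C)$ bits. Any other value comes from a point
that is not last, and hence is first, so its exit is determined by the content
of its stretch. This stretch has length at most $3\Lambda$, and together with
its two flanking characters it has an occurrence that crosses a boundary, which
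marks it. Thus the number $j$ of distinct such values is at most $\mu_C$. By
concavity their gaps take $O(j\log(2+N_Ct/(pj)))=O(N_C+\mu_C\log(t/p))$ bits.

Assume now that $W=R^eZ$ is low or high. A key that does not start with $R^eC$
compares with $W$ as it compares with $R^eC$. A key that starts with $R^{e+1}C$
is smaller than $W$ if $W$ is high, and larger otherwise. We know the intervals
of these two strings, so it remains to find the interval of $W$ in the sublist
$\Y^e$ of the keys with exponent $e$. If $e=0$ this interval is given. In
particular, we can compute the interval of $Z$ in $\Y_C$.

For $e\geq1$, let $\LS^e$ be the sorted list of the strings $R^eY$, where $Y$
is the right key of a point whose left key ends with $R^eC$ but not with
$R^{e+1}C$. These points occupy the difference of two intervals of $\X_C$,
which we get from the mirror image of the sequences above. The interval of $W$
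in $\LS^e$ is then obtained from the interval of $Z$ in $\Y_C$ with $O(1)$
range counting queries. Consider a key in $\Y^e$, where $|R^eC|\leq60t$, and
let $c$ be its point. Since $c$ is first, in every occurrence of
$T[c-p..c+61t)$ the position that corresponds to $c+ep$ is a last occurrence of
$C$ preceded by exactly $e$ copies of $R$. By Property \ref{obs:complete}, the
key shares its first $60t$ characters with a string in $\LS^e$. Thus Property
\ref{obs:transfer} converts intervals in $\LS^e$ to intervals in $\Y^e$. We
store its table for every such nonempty $\Y^e$, indexed by the number of keys
with exponent smaller than $e$. A point contributes to at most one list $\Y^e$
and to at most one list $\LS^e$, so these tables take $O(N_C)$ bits.
\end{proof}

We now move from one level to the next. The following lemma is a step of
backward search that prepends an entire block of characters, in which a range
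counting query plays the role of the rank query on the BWT.

\begin{lemma}\label{lemma:step}
Let $t=t_k$, let $C'$ be a core of level $k+1$, and let $(\lambda,\lambda')$ be
either $(|C'|,36t)$ or $(36t,60t)$. Let $A$ be the prefix of length $\lambda$
of a key in $\Y^\circ_{C'}$. There are a table, and an occurrence in $A$ of a
core $C$ of level $k$, at an offset $o$ that depends only on $A$, such that for
every string $W$ that starts with $A$ and has length at most $\lambda'$:
\begin{enumerate}
\item the tail of $Z=W[o+1..|W|]$ with respect to $C$ has length at most $36t$;
\item the interval of $W$ in $\Y^\circ_{C'}$ can be computed in $O(\log^4n)$
time from the interval of $Z$ in $\Y_C$ and from three intervals that depend
only on $A$: those of $A$ in $\Y^\circ_{C'}$, of $A[1..o+|C|]$ in $\X_C$, and
of $A[o+1..\lambda]$ in $\Y_C$.
\end{enumerate}
All the tables of a level take $O(\gamma)$ bits in expectation.
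\end{lemma}
\begin{proof}
We have $12t\leq|C'|<19t$. By Lemma \ref{lemma:cores}, the last $12t$
characters of $A$ contain a core of level $k$: let $C$ be the one that ends
first, and the shortest in case of ties. If $C$ is aperiodic, $o$ is its
offset. Otherwise, consider the stretch of $A$ that contains it. If the stretch
does not reach the left end of $A$, we let $o$ be the offset of the leftmost
occurrence of $C$ in the stretch, and otherwise we take the rightmost. In all
cases the tail of $Z$ starts at offset at least $\lambda-12t$ in $W$, so its
length is at most $\lambda'-\lambda+12t\leq36t$.

Let $Y$ be any key in $\Y^\circ_{C'}$ that starts with $A$. We claim that
$Y[1..\lambda']$ certifies the occurrence of $C$ at offset $o$. String $A$
already certifies it, unless the stretch is the whole of $A$. In that case $C'$
is a periodic core with the same root $R$ as $C$. Since $Y$ comes from a last
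point, it does not start with $C'R$, which is shorter than $36t$. Thus $A=C'$,
the chosen occurrence of $C$ is a suffix of $A$, and $Y[1..\lambda']$ certifies
that it is last.

Consider the points of $C$ whose left key ends with $A[1..o+|C|]$ and whose
right key starts with $A[o+1..\lambda]$. They are the points in a rectangle.
Let $\LS_A$ be the sorted list of their right keys, each preceded by $A[1..o]$.
We get the interval of $W$ in $\LS_A$ by counting the points of the rectangle
that lie below each end of the interval of $Z$. By the claim and by Property
\ref{obs:complete}, every key in $\Y^\circ_{C'}$ that starts with $A$ shares
its first $\lambda'$ characters with a string in $\LS_A$. Thus the table of
Property \ref{obs:transfer} gives the interval of $W$ among such keys, and we
add to it the left end of the interval of $A$. We index the table by this left
end and by the choice of $\lambda$.

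The total size of the tables is linear in the number of points of level $k+1$
plus $\sum_{C'}\sum_A|\LS_A|$. If a point $c$ contributes to $\LS_A$, then $A$
occurs at a position in $[c-36t..c]$. By Lemma \ref{lemma:cores}, only $O(1)$
such strings $A$ are periodic cores. Every other $A$ certifies the occurrence
of $C'$ with which it starts, and an anchor of level $k+1$ accounts for at most
two strings $A$. The sum is therefore $O(\sum_g a_k(g)(1+a_{k+1}(g)))$, where
$a_i(g)$ is the number of anchors of level $i$ within distance $100t$ of
boundary $g$. Consecutive levels use independent hashes, so this has
expectation $O(\gamma)$.
\end{proof}

\begin{lemma}\label{lemma:test}
Let $W$ be a string of length at most $36t$ that contains a core $C$ that
occurs in $T$. There is an occurrence of $C$ in $W$, at some offset $o$, such
that we can decide whether $W$ occurs in $T$ in $O(\log^4n)$ time, given the
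interval of $W[1..o+|C|]$ in $\X_C$ and the interval in $\Y^\circ_C$ of the
tail of $Z=W[o+1..|W|]$.
\end{lemma}
\begin{proof}
We compute the interval of $Z$ in $\Y_C$, using Lemma \ref{lemma:periodic} if
$C$ is periodic, and we query the grid of $C$ with the two intervals. For any
choice of $o$, a point in this rectangle yields an occurrence of $W$. If $C$ is
aperiodic, or if its stretch is not the whole of $W$, we choose an occurrence
that $W$ certifies, and the converse holds by Property \ref{obs:complete}.

Otherwise $W$ is periodic, with a root $R$ of length $p$, and we let $o<p$ be
the offset of the leftmost occurrence of $C$. In addition to the rectangle, we
test whether the interval of $RZ$ in $\Y_C$ has positive size. String $RZ$ has
the same tail as $Z$ and it ends with $W$, so this test is available, and if it
succeeds then $W$ occurs. Conversely, assume that $W$ occurs, and take its
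leftmost occurrence inside a stretch of $T$. If the occurrence of $C$ at offset
$o$ is not first, then the one at offset $o-p$ is first, or else we could shift
$W$ to the left by $p$. We apply Property \ref{obs:complete} to this occurrence
of $W$ extended by $2p$ characters to the left: in the former case the
rectangle contains a point, and in the latter case a key starts with $RZ$.
\end{proof}

Putting the levels together, we obtain the main result of the paper. The
additional character in its statement will be used in Section
\ref{sec:locate}.

\begin{theorem}\label{thm:test}
Let $T$ be a string of length $n$ with an attractor of size $\gamma$. There is
a data structure of $O(\gamma)$ words with which we can preprocess any pattern
$P\in\Sigma^m$ in $O(m\log^6n)$ time, and then decide in $O(\log^5n)$ time
whether any given substring $P[i..j]$ occurs in $T$. The same holds for strings
$aP[i..j]$ and $P[i..j]a$, where $a\in\Sigma$ does not occur in $P$. Queries
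are deterministic and always correct. Given the attractor, the structure can be
built in expected polynomial time.
\end{theorem}
\begin{proof}
For every level, and for every core $C$ of that level that occurs in $T$, we
store a record that contains the sizes of its four lists, its grid (Lemma
\ref{lemma:counting}), and the tables of Lemmas \ref{lemma:periodic} and
\ref{lemma:step} with their mirror images. We find records through one minimal
perfect hash function on the level, length and fingerprint of their cores.
Level zero has $O(\gamma)$ points with keys of constant length, and we store
its lists explicitly. We also store in sorted order the $O(\gamma)$ distinct
substrings of $T$ of length at most $72$, and $O(1)$ words for the fingerprints
and the hashes. By Theorem \ref{thm:cost} and by Lemmas \ref{lemma:marks},
\ref{lemma:periodic} and \ref{lemma:step}, the expected size is
$O(\gamma\log n)$ bits. Every component can be built from its definition in
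expected polynomial time, and by Markov's inequality a constant expected number
of draws of $h_0$ and $h_1$ yields a structure of this size.

Given $P$, we compute the fingerprints of its prefixes, and its maximal
repetitions with their periods \cite{KK99}, in $O(m\log n)$ time. In every
level the stretches of $P$ are among such repetitions, and they have total
length $O(m)$, because two of them overlap by less than $2t$. Thus, in $O(m)$
time per level, we can compute their roots \cite{Duv83}, the hashes of all
windows and, by sliding-window minima, all the occurrences of cores in $P$. At
most two cores of a level start at the same position. With $O(m)$ more words
per level we can find in constant time the offsets $o$ of Lemmas
\ref{lemma:step} and \ref{lemma:test}, the exponent of a substring, and whether
it is low or high.

We then process the levels in increasing order, maintaining the following
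invariant for every processed level $k$:
\begin{quote}
For every occurrence in $P$ of a core $C$ of level $k$, we know whether $C$
occurs in $T$. If it does, we can compute in $O((k+1)\log^4n)$ time the
interval in $\Y^\circ_C$ of every substring of $P$ of length at most $36t_k$
that starts with this occurrence, and symmetrically for $\X^\circ_C$.
\end{quote}
By Lemma \ref{lemma:periodic}, we can then compute intervals in $\Y_C$ and
$\X_C$ within the same time, for substrings of length at most $60t_k$ whose
tail has length at most $36t_k$. Moreover, we can decide whether any substring
$W$ of $P$ with $|W|\leq36t_k$ occurs in $T$. If $|W|\leq72$ we look it up.
Otherwise we take the lowest level with $|W|\leq36t$. Then $|W|>12t+1$, so $W$
contains a core of that level. If this core does not occur in $T$ we answer no,
and otherwise we apply Lemma \ref{lemma:test}.

The invariant holds for level zero by binary search. Consider an occurrence in
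$P$ of a core $C'$ of level $k+1$. Since $|C'|\leq36t_k$, we can test whether
$C'$ occurs in $T$, and we evaluate the perfect hash function only if it does.
The interval of $C'$ in $\Y^\circ_{C'}$ is the entire list. We compute and save
the three intervals of Lemma \ref{lemma:step} for $A=C'$, which lets us handle
substrings of length up to $36t_k$. In particular we get the interval of the
substring $A$ of length $36t_k$ that starts at this position, if it exists. If
this interval has size zero, it is also the interval of every extension of $A$.
Otherwise we compute and save the other two intervals for this $A$, which lets
us handle all lengths up to $60t_k\geq36t_{k+1}$. Once these values are saved,
a query at level $k+1$ takes $O(\log^4n)$ time plus \emph{one} query at level
$k$, namely for the tail of $Z$. This proves the invariant. We issue $O(m)$
queries per level, so preprocessing takes $O(m\log^6n)$ time and $O(m\log n)$
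words of working space. The last level covers all lengths up to $n$, and longer
strings on $\Sigma$ do not occur in $T$.

Finally, consider $W=P[i..j]a$, the other case being symmetric. Since
$|W|>12t+1$, we can choose the core inside $P[i..j]$. All its occurrences in
$W$ lie inside $P[i..j]$, because it does not contain $a$. Thus the left part
in Lemma \ref{lemma:test} is a substring of $P$. For the right part, every
recursive query is a suffix of $W$ that starts with a core that lies in $P$. It
uses saved values only for a proper prefix $A$ of itself, which is again a
substring of $P$, so the same procedure applies.
\end{proof}

The \emph{matching statistics} of $P$ is the array $\mathtt{MS}[1..m]$ in which
$\mathtt{MS}[i]$ is the length of the longest prefix of $P[i..m]$ that occurs
in $T$. A \emph{maximal exact match} is an interval of $P$ that occurs in $T$
and that is not contained in a larger such interval.

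\begin{corollary}\label{cor:ms}
There is a data structure of $O(\gamma)$ words that computes the matching
statistics and all the maximal exact matches of a pattern of length $m$ in
$O(m\log^6n)$ time. In particular, $O(z)$, $O(b)$ or $O(g_{rl})$ words suffice.
\end{corollary}
\begin{proof}
Since $i+\mathtt{MS}[i]$ is nondecreasing, a window that slides on $P$ finds
all values with at most $2m$ tests of Theorem \ref{thm:test}. A maximal exact
match starts at $i$ iff $\mathtt{MS}[i]>0$, and either $i=1$ or
$\mathtt{MS}[i-1]\leq\mathtt{MS}[i]$. An LZ77 factorization, a macro scheme and
a run-length grammar each induce an attractor whose size is at most
proportional to their own \cite{KP18}.
\end{proof}

\section{Combining substring tests and blind search}\label{sec:locate}

The grids of Section \ref{sec:search} store no text positions. To return an
occurrence we add one ordinary grid on the boundaries, as in LZ77 indexes
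\cite{KU96}, together with two compact tries whose edge labels are not stored.
Searching such a trie gives the right answer when the query is a prefix of one
of its strings \cite{BBPV10}, and this condition is normally verified by
extracting text. Following the way the run-length BWT is combined with the
compact directed acyclic word graph in \cite{BCGPR15}, we let another structure
certify the condition before the search starts.

\begin{theorem}\label{thm:locate}
Let $T$ be a string of length $n$ with an attractor of size $\gamma$. There is
a data structure of $O(\gamma)$ words that, given a pattern $P\in\Sigma^m$,
returns the position of an occurrence of $P$ in $T$, or reports that there is
none, in $O(m\log^6n)$ time.
\end{theorem}
\begin{proof}
There are at most $\gamma$ distinct characters in $T$, so we handle $m=1$ by
storing one position for each. Assume $m\geq2$. Let $\$$ and $\&$ be two new
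characters, and let $T'$ consist of $T[1..n-1]$, followed by
$\&\,T[1..g-1]\,\$\,T[g..n-1]$ for every boundary $g\in[2..n-1]$, followed by
$\#$. A substring of $T'$ without $\$$, $\&$ and $\#$ occurs in $T$, so
$\Gamma$ and the positions of these three characters form an attractor of $T'$
of size $O(\gamma)$. Since $|T'|=O(n^2)$, the structure of Theorem
\ref{thm:test} for $T'$ takes $O(\gamma)$ words. With it we can decide, for
every $s\in[2..m]$, whether $\$P[s..m]$ and $P[1..s-1]\$$ occur in $T'$, i.e.
whether $P[s..m]$ follows some boundary in $T$ and whether $P[1..s-1]$ precedes
some boundary.

For the same boundaries $g$, we build the compact trie of the strings
$T[g..n]$ and the compact trie of the reversed strings $T[0..g-1]$. Every edge
stores its first character, and every node stores its range of leaves, and the
length and fingerprint of the substring of $T$ that it represents. We also
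store a centroid decomposition of each trie, and a wavelet matrix \cite{CNO15}
on the grid that connects the two leaves of every boundary. All this takes
$O(\gamma)$ words.

Assume that both tests succeed for a value of $s$, and let $Q=P[s..m]$. Since
$Q$ occurs in $T$, fingerprints decide without error whether the label of a
node is a prefix of $Q$. We perform this comparison at the centroid. If it
fails we continue in the component of the parent, and otherwise we continue in
the component of the child selected by the next character of $Q$, stopping when
there is no such component. In $O(\log^2n)$ time we find the deepest node whose
label is a prefix of $Q$. The leaves that start with $Q$ are those of this
node, if its label is $Q$, and those of the selected child otherwise. We search
for the reverse of $P[1..s-1]$ in the other trie in the same way, and we look
for a boundary $g$ in the resulting rectangle. If there is one, $P$ occurs at
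position $g-s+1$. If $P$ occurs in $T$, then one of its occurrences crosses a
boundary, so some value of $s$ succeeds.
\end{proof}

The same structure gives a position in $T$ for any maximal exact match found by
Corollary \ref{cor:ms}, in $O(\log^6n)$ time per character of the match.

\newpage

\section*{Appendix}

\subsection*{Proof of Lemma \ref{lemma:cores}}

\begin{proof}
A string of length $12t$ has windows at offsets $0,\dots,2t$. If one of them is
periodic, its root occurs at an offset smaller than $p$ inside the window, and
the periodic core that starts there is shorter than $8t+p$, so it fits in the
window. Otherwise, let $u$ be the offset of a window of minimum hash. An
aperiodic core starts at offset $u$ if $u\leq t$, and at offset $u-t$ if $u>t$.

For the second claim we use the usual analysis of min-wise hashing
\cite{Ind01}. Consider $t+1$ consecutive windows of $T$, none of which is
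periodic. They are pairwise distinct, since two equal windows at distance at
most $t$ would be periodic. Thus their fingerprints are distinct, and their
hashes are uniform and 5-wise independent. Let $q>t$ be the size of the field,
and condition on the hash of the first window being $v$. The number of other
windows with smaller hash has mean $\theta=tv/q$, and its fourth central moment
is at most $\theta+3\theta^2$. If $\theta\geq1$, this number is therefore zero
with probability $O(1/\theta^2)$. Averaging over $v$ gives probability
$O(1/t)$, and the same holds for the last window.

Finally, occurrences of periodic cores that start among $t$ consecutive
positions overlap by more than $2t$. Thus they lie in the same stretch, they
are occurrences of the same core, and at most two of them are anchors.
\end{proof}

\subsection*{Proof of Lemma \ref{lemma:counting}}

\begin{proof}
Let $K_0=1$, $K_1=2$ and $K_{j+1}=K_j^2$ for $j\geq1$, and let $J$ be the
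smallest index with $K_J>N_C$. \emph{Tier} $j$ divides the grid into columns
and rows of width $K_j$, and it has $\cells_C(K_j)$ nonempty cells. Tier $J$
has just one cell. It suffices to count the points in $[0..x)\times[0..y)$ for
$x,y\leq N_C$. Let $x_j=K_j\lfloor x/K_j\rfloor$ and
$y_j=K_j\lfloor y/K_j\rfloor$. The query is the disjoint union, over all $j<J$,
of the rectangles
\[
[x_{j+1}..x_j)\times[0..y_j)
\qquad\mbox{and}\qquad
[0..x_{j+1})\times[y_{j+1}..y_j).
\]
The first is a union of cells of tier $j$ inside one column of tier $j+1$, and
the second is a union of cells of tier $j$ inside one row of tier $j+1$. We
describe the structure for the first kind, and we store a transposed copy for
the second.

We list the nonempty cells of tier $j$, grouped by their column in tier $j+1$,
and sorted by row inside every group. The starting positions of the groups form
a nondecreasing sequence. For every cell we store its number of points, its row
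and column relative to the cell of tier $j+1$ that contains it, and the
position of that parent cell inside its own group. The group of the parent
contains at most $K_{j+2}$ points, and hence at most as many cells, so every
field takes $O(\log K_{j+1})$ bits. The absolute row of a cell is recovered by
following parents, in $O(J\log n)$ time. By binary search we can thus find, in
the group of the column that contains $x$, the range of the cells that lie
below $y_j$. It remains to add the numbers of points of the cells in this range
whose relative column is smaller than $(x_j-x_{j+1})/K_j$.

To do so we use sampled sums, as in \cite{NNR13}. We build a wavelet matrix
\cite{CNO15} on the relative columns. It has $O(\log K_{j+1})$ layers, each
obtained by stably partitioning the previous one according to one bit, and it
takes $O(1)$ bits per cell in every layer. It decomposes the cells to be added
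into at most one range per layer. We store the numbers of points in the order
of the last layer. In every layer we store their prefix sum after every
$\lceil\log n\rceil$ cells, which takes again $O(1)$ bits per cell. The sum of
a range is obtained from two samples and from $O(\log n)$ individual cells.
Each such cell is followed to the last layer with $O(\log n)$ rank queries,
which take $O(\log n)$ time each. A range costs $O(\log^3n)$ time, and all
tiers together have $O(\log n)$ layers, so the query takes $O(\log^4n)$ time.
The space is $O(\sum_{j<J}\cells_C(K_j)\log K_{j+1})=O(\cost(C))$ bits.
\end{proof}

\end{document}
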